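\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Schr\"odinger flows at critical regularity]{Schr\"odinger flows into
K\"ahler manifolds with large data of critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

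\begin{abstract}
The Schr\"odinger flow from $\RR^n$ into any compact K\"ahler manifold is shown
to be locally well posed for data of arbitrary size in $H^s$, for every
$s\ge\max\{1,n/2\}$ and uniformly in a damping parameter. This covers the
scaling-critical space when $n\ge2$ and all maps of finite energy when $n\le 2$.
For $n\ge2$ the exponent $n/2$ cannot be lowered.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a compact K\"ahler manifold with complex structure $J$. By Nash's
theorem we may regard $N$ as a Riemannian submanifold of some $\RR^p$. The energy
and the tension field of a map $u:\RR^n\to N$ are
\[
E(u)=\frac12\int_{\RR^n}|\p u|^2dx,\qquad \tau(u)=D_j\p_ju,
\]
where $D$ is the Levi-Civita connection pulled back by $u$, and repeated indices
are summed. The Hamiltonian flow of $E$ is the Schr\"odinger flow
$\p_tu=J\tau(u)$. Allowing for damping with a coefficient $\beta\ge0$, we arrive
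at the problem
\begin{equation}\label{flow}
\p_tu=J(u)\tau(u)+\beta\tau(u),\qquad u(0)=u_0.
\end{equation}
The equation is invariant under $u\mapsto u(\la^2t,\la x)$, so its critical
Sobolev exponent is $n/2$. It can be written as
\begin{equation}\label{weak}
\p_tu=Z(u)\Delta u=\p_j\big(Z(u)\p_ju\big)-\p_j\big(Z(u)\big)\p_ju,
\end{equation}
where $Z(y)$ is the orthogonal projection onto $T_yN$ followed by $\beta+J(y)$.
The last expression is a distribution whenever $u$ has finite energy.

\begin{defn}
For $s\ge1$, $\cH^s$ is the set of maps $u:\RR^n\to N$ with $\p u\in H^{s-1}$,
with the distance $\|\p u-\p u'\|_{H^{s-1}}+\|u-u'\|_{L^2(|x|<1)}$. We set
$\cH^\infty=\bigcap_s\cH^s$. A \emph{smooth solution} on $[0,T]$ is a solution
that lies in $C([0,T],\cH^s)$ for every $s$. For $Q\in N$ and $s>0$, $H^s_Q$ is
the set of maps $u:\RR^n\to N$ with $u-Q\in H^s$, with the distance of $H^s$.
\end{defn}

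Thus $\cH^1$ is the space of all maps of finite energy. Our main result is the
following.

\begin{theorem}\label{main}
Let $n\ge1$, $s_n=\max\{1,n/2\}$ and $\beta_0>0$. For every point of $\cH^{s_n}$
there are an open neighborhood $\cU\subset\cH^{s_n}$ and a time $T>0$ with the
following properties.
\begin{enumerate}
\item[(i)] For $u_0\in\cU\cap\cH^\infty$ and $\beta\in[0,\beta_0]$, problem
\eqref{flow} has a unique smooth solution $u$ on $[0,T]$.
\item[(ii)] For every real $s\ge s_n$, the map $(u_0,\beta)\mapsto u-u_0$ has a
unique continuous extension
\[
(\cU\cap\cH^s)\times[0,\beta_0]\longrightarrow C\big([0,T],H^s(\RR^n,\RR^p)\big).
\]
The resulting maps $u$ take values in $N$ and solve \eqref{weak}. If $n\ge2$,
they satisfy $\p u\in L^4([0,T],L^{2n})$.
\item[(iii)] If $s>n/2$ and $s\ge1$, then $\cU$ can be chosen to contain any
given bounded subset of $\cH^s$. If $n=1$, one can take $\cU=\cH^1$ and any $T$.
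\end{enumerate}
\end{theorem}

In particular, for every $s\ge s_n$ the flow preserves $H^s_Q$ and is continuous
on it, and the damped solutions converge in this topology as $\beta\to0$. No
condition is placed on the size or the homotopy class of the data. Below the
exponent $n/2$ the theorem fails, even for the simplest target.

\begin{proposition}\label{sharp}
Let $N$ be the flat torus $\CC/2\pi(\mathbb Z+i\mathbb Z)$, let $\beta=0$, and let
$0<s<n/2$, $s\ne1$. There are smooth solutions $u^k$ and times $t_k\downarrow0$
such that $\|u^k(0)-Q\|_{H^s}\to0$ and $\|u^k(t_k)-Q\|_{\dot H^s}\to\infty$.
\end{proposition}

For large data and general targets, the earlier results on $\RR^n$, $n\ge2$, rest
on the energy method. Kenig, Lamm, Pollack, Staffilani and Toro \cite{KLPST}
proved that \eqref{flow} is locally well posed in $H^s_Q$ for $s\ge[n/2]+5$,
using a fourth order regularization. The parabolic scheme of Ding and Wang
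\cite{DW} and the hyperbolic scheme of McGahagan \cite{McG} reach the integers
$s>n/2+1$. Tu and Zhou \cite{TZ} recently passed this barrier on the torus
$\mathbb T^n$. They obtain $s>n/2+5/6$ for compact K\"ahler targets, and
$s>n/2+1/2$ for $N=S^2$ and $n\ge3$. For maps from $\RR^2$ to $S^2$, the gauged
system has solutions at the level $s>3/2$ \cite{Ka,KN}, and they are unique at the
level $s>7/4$ \cite{KK}.

Closer to scaling, the well-posedness results known to us require smallness. For
$N=S^2$, small data were treated in subcritical spaces in \cite{IK,Be}, and
globally in the critical Sobolev space in \cite{BIK,BIKT}. Li \cite{Li1,Li2}
extended the critical small data theory to compact K\"ahler targets. Dodson and
Marzuola \cite{DM} allow smooth data on $\RR^2$ that are small only in a critical
Besov norm. For small data into $S^2$ and $n\ge3$, estimates uniform in $\beta$
are due to Guo and Huang \cite{GH}. Continuation criteria for smooth solutions on
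$\RR^2$ below the ground state energy appear in \cite{Sm,DS,CH}. When $n=1$,
global well-posedness in $H^1$ for $N=S^2$ goes back to \cite{CSU}, while general
targets are treated for smoother data in \cite{RRS}.

Our proof mollifies the data at scale $h$ and leaves the equation unchanged. This
gives a family $u^h$ of exact solutions. The field $\psi_h=h\p_hu^h$ solves the
linearized equation, and it serves as the Littlewood--Paley piece of the solution
at frequency $1/h$. Arguments of this kind come from Tataru's work on wave maps
\cite{Tat}; see also \cite{IT1}. We then use the same family to fix the gauge, by
parallel transport in $h$. This is modeled on Tao's caloric gauge \cite{Tao}, as
used in \cite{BIKT}. It has the same cancellation, but there are no commutators
between the Schr\"odinger flow and a heat flow to estimate, and the curvature of
$N$ enters only through pointwise bounds.

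The connection is not small, even on short time intervals. We control it with a
covariant bilinear estimate, in which only its curvature appears, and then recover
the Strichartz estimate by duality. The proof of bilinear estimates by interaction
Morawetz identities is due to Planchon and Vega \cite{PV}. It was brought to
Schr\"odinger maps in \cite{Sm,Do,DS} and developed further in \cite{IT2}. Testing
against free waves, and closing a bootstrap with separate constants for the energy
and Strichartz norms, are also features of \cite{DM}.

\begin{rem}
As in \cite{BIKT,TZ}, rough solutions are unique as limits of smooth solutions. We
do not prove uniqueness among all distributional solutions. For $n=1$ the range
$1/2\le s<1$ is left open. For $n=2$ the time $T$ cannot depend on the energy
alone, in view of scaling and the blow-up solutions of \cite{MRR}.
\end{rem}

\medskip\noindent{\bf Notation.}
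We write $\p$ for the spatial gradient, $\langle\cdot,\cdot\rangle$ for real inner
products, $\|\cdot\|_r$ for the norm of $L^r(\RR^n)$, and $L^aL^b$ for
$L^a_tL^b_x$. The Fourier variable is $\zeta$. For a function on $(0,1]$ we set
$\|a\|_*^2=\int_0^1a(h)^2\,dh/h$. The constants implicit in $\les$ may depend on
$n$, $N$, $\beta_0$ and the bound $K$ of Definition~\ref{adm}. Subscripts indicate
any further dependence.

\section{A regularization by exact solutions}

\subsection{Geometric preliminaries}

Along a map $u$ depending on $t$, $x$ and possibly other parameters, we have
$D_\mu\p_\nu u=D_\nu\p_\mu u$ and $[D_\mu,D_\nu]=R(\p_\mu u,\p_\nu u)$. Since $J$
is parallel, $u^*TN$ is a Hermitian bundle with a unitary connection, and we write
$i$ for $J$. Put
\[
z=\beta+i,\qquad L=D_t-zD_jD_j,\qquad D^bu=D^{b-1}\p u.
\]
A section $\xi$ of $u^*TN$ is also an $\RR^p$-valued function, and
$\p_j\xi=D_j\xi+\II(\p_ju,\xi)$, where $\II$ is the second fundamental form of
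$N$. By induction, if $|D^bu|\les h^{-b}$ for $1\le b\le k$, then
\begin{equation}\label{equiv}
\sum_{a\le k}h^a|\p^a\xi|\approx_k\sum_{a\le k}h^a|D^a\xi|.
\end{equation}

The derivative $\xi$ of a family of solutions of \eqref{flow} with respect to a
parameter solves the linearized equation $L\xi=zR(\xi,\p_ju)\p_ju$. Commuting $L$
with $D$ and using $\p_tu=z\tau(u)$, we get by induction
\begin{equation}\label{Lxi}
|LD^k\xi|\les_k\sum|D^a\xi|\,|D^{b_1}u|\cdots|D^{b_m}u|,
\qquad m\ge2,\quad a+\textstyle\sum b_i=k+2.
\end{equation}
In all such sums $b_i\ge1$. Taking $\xi=\p_ju$ gives
\begin{equation}\label{Lu}
|LD^\ell u|\les_\ell\sum|D^{b_1}u|\cdots|D^{b_m}u|,
\qquad m\ge3,\quad\textstyle\sum b_i=\ell+2.
\end{equation}
For any unitary connection and any section $\xi$ we have the energy identity
\begin{equation}\label{energy}
\frac12\frac d{dt}\|\xi\|_2^2+\beta\|D\xi\|_2^2=\int\langle\xi,L\xi\rangle\,dx.
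\end{equation}
Finally, $\frac d{dt}E(u)=-\beta\|\tau(u)\|_2^2$.

\subsection{Smooth solutions}

Let $\cJ(y)$ be the projection onto $T_yN$ followed by $J(y)$, extended to a
smooth field of skew-symmetric matrices on $\RR^p$. Then \eqref{flow} reads
\begin{equation}\label{ambient}
\p_tu=(\beta+\cJ(u))\Delta u-\beta\,\II(u)(\p_ju,\p_ju).
\end{equation}
We need the classical theory only for $\beta>0$.

\begin{proposition}\label{classical}
Let $0<\beta\le\beta_0$ and $u_0\in\cH^\infty$.
\begin{enumerate}
\item[(a)] There is a maximal smooth solution. It can be continued as long as each
norm $\|\p u(t)\|_{H^k}$ stays bounded.
\item[(b)] If $h\mapsto u_0^h-u_0$ is a smooth curve in $H^\infty$, with
$u_0^h\in\cH^\infty$, then the lifespan of the corresponding solution $u^h$ is
lower semicontinuous in $h$. Moreover $u^h-u_0$ is a smooth $H^\infty$-valued
function of $(h,t)$.
\item[(c)] For each integer $k\ge2n$, the solution exists and is bounded in
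$\cH^{k+1}$ on some interval. The length of the interval and the bound depend only
on $k$, $\beta_0$ and $\|\p u_0\|_{H^k}$.
\end{enumerate}
\end{proposition}

Parts (a) and (b) are standard, because \eqref{ambient} is a strongly parabolic
system for $u-u_0$; see \cite[Ch.~15]{Tay}. Part (c) is the covariant energy
estimate of \cite{DW} and \cite[\S5]{KLPST}. It follows from \eqref{Lu} and
\eqref{energy}, on placing the factor of highest order in $L^2$ and the others in
$L^\infty$. The next lemma will let us pass to $\beta=0$.

\begin{lemma}\label{stable}
For $\beta\ge0$, a smooth solution is determined by its initial value. Let $u^i$
be smooth solutions on $[0,T]$ with parameters $\beta_i\to\beta$. Suppose that
$u^i(0)\to u_0$ in $\cH^1$, and that $\p u^i$ is bounded in $L^\infty H^k$ for
every $k$. Then \eqref{flow} has a smooth solution $u$ on $[0,T]$, and
$u^i-u^i(0)\to u-u_0$ in $C([0,T],H^k)$ for every $k$.
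\end{lemma}

\begin{proof}
The difference $w=u'-u$ of two smooth solutions with the same data lies in
$C^1([0,T],H^\infty)$, and
\[
\p_tw=(\beta+\cJ(u))\Delta w+(\cJ(u')-\cJ(u))\Delta u'+\beta\,O(|w|+|\p w|).
\]
Pair this with $w-\Delta w$ and integrate by parts. Since $\cJ$ is skew, we get
$\frac d{dt}\|w\|_{H^1}^2\le C\|w\|_{H^1}^2$. Hence $w=0$.

By the Arzel\`a--Ascoli theorem and uniqueness, $u^i$ converges in
$C^\infty_{\rm loc}$ to a smooth solution $u$. Let $\chi_R\ge0$ vanish for $|x|<R$
and equal $1$ for $|x|>2R$, with $|\p\chi_R|\les1/R$. Then
\[
\frac d{dt}\int\chi_R|\p u^i|^2=-2\beta_i\int\chi_R|\tau(u^i)|^2
-2\int\p_j\chi_R\langle\p_tu^i,\p_ju^i\rangle\le\frac CR.
\]
Therefore $\p u^i\to\p u$ in $C([0,T],L^2)$, and by interpolation in every
$C([0,T],H^k)$. Integrating $\p_tu=Z(u)\Delta u$ in time completes the proof.
\end{proof}

\subsection{The regularized flows}

Fix a smooth radial function $\varphi$ that equals $1$ for $|\zeta|\le1$ and
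vanishes for $|\zeta|\ge2$. Let $S_h$ be the multiplier with symbol
$\varphi(h\zeta)$. For $u_0\in\cH^{s_n}$ and $0<h\le1$ put $v_h=S_hu_0$ and
$g_h=h\p_hv_h$, and define the frequency envelope $\omega\ge0$ by
\[
\omega(h)^2=\int\min\Big\{h\langle\zeta\rangle,
\frac1{h\langle\zeta\rangle}\Big\}^{1/2}
\langle\zeta\rangle^{n-2}|\widehat{\p u_0}(\zeta)|^2\,d\zeta .
\]
Then $\omega(h')\le\max\{h/h',h'/h\}^{1/4}\omega(h)$ and
$\sup\omega+\|\omega\|_*\les\|\p u_0\|_{H^{n/2-1}}$. Also $\omega(h)\to0$ as
$h\to0$. Plancherel's theorem and the Cauchy--Schwarz inequality give
\[
h^{-n/2}\big(\|g_h\|_2+\|u_0-v_h\|_2\big)+h\|\p v_h\|_\infty\les\omega(h).
\]
Averaging $|v_h(x)-u_0(y)|$ over $|y-x|<h$, we deduce that
\begin{equation}\label{dist}
\sup_x\dist(v_h(x),N)\les\omega(h).
\end{equation}
The constants in these bounds depend only on $n$. Fix $\delta_0>0$ such that the
nearest point projection $\Pi$ onto $N$ is smooth on the $2\delta_0$-neighborhood
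of $N$.

\begin{defn}\label{adm}
A map $u_0\in\cH^{s_n}$ is \emph{$K$-admissible} if
$\|\p u_0\|_{H^{s_n-1}}\le K$ and $\dist(v_h(x),N)\le\delta_0$ for all $x$ and all
$0<h\le1$. For such $u_0$ and $0<\beta\le\beta_0$, let $u^h$ be the smooth
solution with data $u_0^h=\Pi(v_h)$, and let $\psi_h=h\p_hu^h$.
\end{defn}

We have $\psi_h(0)=d\Pi(v_h)g_h$ and $|\p^bv_h|\les_bh^{-b}$, and $\hat g_h$ is
supported where $1\le h|\zeta|\le2$. The Gagliardo--Nirenberg inequality and the
boundedness of $v_h$ give $\|D^\ell u_0^h\|_2\les_\ell\|\p^\ell v_h\|_2$. Hence
\begin{equation}\label{data}
\|D^k\psi_h(0)\|_2\les_kh^{-k}\|g_h\|_2\quad(k\ge0),\qquad
\|D^\ell u_0^h\|_2\les_\ell h^{s_n-\ell}\quad(\ell\ge s_n).
\end{equation}
Moreover $E(u_0^h)\les1$ and $|u_0^h-u_0|\le2|v_h-u_0|$.

\section{Analytic preliminaries}

Let $P_1=S_1$, and let $P_\la=S_{1/\la}-S_{2/\la}$ for $\la=2,4,8,\dots$. Except in
Lemma~\ref{sum}, we assume in this section and the next that $n\ge2$. Set
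\[
q=\frac{2n}{n-1},\qquad X=L^4L^q,\qquad X'=L^{4/3}L^{q'},\qquad Y=L^4L^{2n},
\]
and $\|f\|_{\cX}^2=\sum_\la\|P_\la f\|_X^2$. H\"older's inequality gives
\[
Y\cdot Y\subset L^2L^n,\qquad X\cdot Y\subset L^2L^2,\qquad
X\cdot L^2L^n\subset X'.
\]
By the Littlewood--Paley and Minkowski inequalities,
\begin{equation}\label{LP}
\|f\|_W^2\les\sum_\la\|P_\la f\|_W^2\quad(W=X,\,Y,\,L^2L^n),\qquad
\sum_\la\|P_\la f\|_{X'}^2\les\|f\|_{X'}^2.
\end{equation}

We use three inequalities for sections of a Hermitian bundle with a unitary
connection. Their constants do not depend on the connection. For $h>0$ and
$2\le r\le\tilde r\le\infty$,
\begin{equation}\label{sob}
\|\xi\|_{\tilde r}\les h^{n/\tilde r-n/r}\sum_{a\le n}h^a\|D^a\xi\|_r.
\end{equation}
For finite exponents that are at least $2$, and for $0\le j\le k$ and
$0\le\alpha<1$,
\begin{align}
\|D^j\xi\|_r&\le C\|\xi\|_{r_0}^{1-j/k}\|D^k\xi\|_{r_1}^{j/k},
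&\frac1r&=\frac{1-j/k}{r_0}+\frac{j/k}{r_1},\label{interp}\\
\|\xi\|_r&\le C\|\xi\|_{r_0}^{1-\alpha}\|D\xi\|_{r_1}^{\alpha},
&\frac1r&=\frac{1-\alpha}{r_0}+\frac\alpha{r_1}-\frac\alpha n.\label{GN}
\end{align}
Inequalities \eqref{sob} and \eqref{GN} follow from the first order scalar
inequalities and Kato's inequality $|\p|\xi||\le|D\xi|$. Inequality \eqref{interp}
follows by integration by parts. See \cite[\S12]{Ha} and \cite[\S4]{KLPST}.

\begin{lemma}\label{product}
If $m\ge3$, $b_i\ge1$ and $b_1+\dots+b_m=\ell+2$, then
\[
\big\||D^{b_1}u|\cdots|D^{b_m}u|\big\|_{q'}\les_\ell
\|\p u\|_n^{m-3}\,\|\p u\|_{2n}^2\,\|D^\ell u\|_q.
\]
\end{lemma}

\begin{proof}
If some $b_i$ equals $\ell$, this is H\"older's inequality. Otherwise put
\[
r=\frac{n(m-1)}{m-2},\qquad\kappa=\frac{m-3}{m-1},\qquad
\theta_i=\frac{b_i-1+\kappa}{\ell-1+\kappa},\qquad\alpha_i=(1-\theta_i)\kappa.
\]
Then $\sum\theta_i=1$, $0\le\alpha_i<1$ and $(\ell-1)\theta_i=b_i-1+\alpha_i$.
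Apply \eqref{GN} to $D^{b_i}u$ with $\alpha=\alpha_i$. Then apply \eqref{interp}
with $\xi=\p u$, $k=\ell-1$, $r_0=r$ and $r_1=q$ to both factors. This gives
\[
\|D^{b_i}u\|_{p_i}\les_\ell\|\p u\|_r^{1-\theta_i}\|D^\ell u\|_q^{\theta_i},
\qquad\frac1{p_i}=\frac{\theta_i}q+\frac{1-\theta_i}{n(m-1)}.
\]
Now $\sum1/p_i=1/q+1/n=1/q'$, and
$\|\p u\|_r^{m-1}\le\|\p u\|_n^{m-3}\|\p u\|_{2n}^2$.
\end{proof}

\begin{lemma}\label{sum}
Let $W$ be a mixed Lebesgue space $L^aL^b$, and let $0<\alpha<k$. Suppose that
$\|G_h\|_W+h^k\|\p^kG_h\|_W\le h^\alpha\gamma(h)$ for $h$ in an interval
$H\subset(0,1]$. Then $G=\int_HG_h\,dh/h$ satisfies
\[
\sum_\la\la^{2\alpha}\|P_\la G\|_W^2\les_{\alpha,k}\int_H\gamma(h)^2\frac{dh}h.
\]
\end{lemma}

\begin{proof}
We have $\la^\alpha\|P_\la G_h\|_W\les\min\{(\la h)^\alpha,(\la h)^{\alpha-k}\}
\gamma(h)$. Apply Schur's test.
\end{proof}

We turn to the bilinear estimate. Let $I$ be a compact time interval. Let
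$D=\p+A$ be a unitary connection on the trivial bundle $\CC^d$ over
$I\times\RR^n$, with smooth coefficients whose derivatives of all orders are
bounded, and let $F_{\mu\nu}=[D_\mu,D_\nu]$. We write $A_x=(A_j)$,
$F_{xx}=(F_{jk})$ and $F_{tx}=(F_{tj})$.

\begin{defn}
A \emph{wave of frequency $\la>0$} consists of such a connection with
$|A_x|\les\la$, and a function $\phi\in C^1(I,H^\infty)$ with $\hat\phi$ supported
in $|\zeta|\le4\la$. It is \emph{annular} if $\hat\phi$ also vanishes for
$|\zeta|<\la/4$. With $f=D_t\phi-iD_jD_j\phi$, its \emph{size} $[\phi]$ is given by
\begin{multline*}
[\phi]^2=\|\phi\|_{L^\infty L^2}^2+\|A_x\phi\|_{L^2L^2}^2\\
+\int_I\!\int\big(|\phi|+\la^{-1}|D\phi|\big)
\big(|f|+|F_{xx}||\phi|+\la^{-1}|F_{tx}||\phi|\big)\,dx\,dt.
\end{multline*}
\end{defn}

\begin{lemma}\label{bilinear}
Let $\phi$ be an annular wave of frequency $\la$ and let $\chi$ be a wave of
frequency $\nu$, possibly with different ranks and connections. Then
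\begin{multline*}
\big\|(|\phi|+\la^{-1}|\p\phi|)(|\chi|+\nu^{-1}|\p\chi|)\big\|_{L^2L^2}\\
\les\nu^{(n-1)/2}\la^{-1/2}[\phi][\chi]+\nu^{n/2}\la^{-1}\|\phi\|_X\|\chi\|_X.
\end{multline*}
\end{lemma}

\begin{proof}
Bernstein's inequality gives $\|\chi\|_Y\les\nu^{n/2-1}\|\chi\|_X$, which settles
the case $\nu>\la$. Let $\nu\le\la$. Put $\rho=|\phi|^2$,
$\pi_j=\langle i\phi,D_j\phi\rangle$ and
$\sigma_{jk}=\langle D_j\phi,D_k\phi\rangle$. A tilde marks the same objects for
$\chi$. Differentiating, we find
\begin{align*}
\p_t\rho&=-2\p_j\pi_j+2\langle\phi,f\rangle,\\
\p_t\pi_j&=-2\p_k\sigma_{jk}+\tfrac12\p_j\Delta\rho+\p_j\langle i\phi,f\rangle\\
&\qquad+2\langle if,D_j\phi\rangle+2\langle D_k\phi,F_{kj}\phi\rangle
+\langle i\phi,F_{tj}\phi\rangle.
\end{align*}
Fix $x_0\in\RR^n$, let $a(x)=(\nu^{-2}+|x-x_0|^2)^{1/2}$, and denote derivatives of
$a$ by subscripts. Define
\[
\mathcal I(t)=\iint a_j(x-y)\big(\pi_j(x)\tilde\rho(y)
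-\rho(x)\tilde\pi_j(y)\big)\,dx\,dy.
\]
Let $\mathcal R$ collect the terms of $\mathcal I'$ that contain $f$, $\tilde f$,
$F$ or $\tilde F$. We have $|\p a|\le1$ and $|\Delta a|\les\nu\le\la$. After
moving the derivatives in $\p_j\langle i\phi,f\rangle$ and
$\p_j\langle i\chi,\tilde f\rangle$ onto $a_j$, we therefore get
\[
\sup_I|\mathcal I|+\int_I|\mathcal R|\,dt\les\la[\phi]^2[\chi]^2.
\]
In the other terms we integrate by parts, using
$-\iint\Delta^2a\,\rho\tilde\rho=\iint a_{jk}\,\p_j\rho\,\p_k\tilde\rho$. This gives
\[
\mathcal I'-\mathcal R=2\iint a_{jk}\big(\sigma_{jk}\tilde\rho
+\rho\tilde\sigma_{jk}-2\pi_j\tilde\pi_k+\tfrac12\p_j\rho\,\p_k\tilde\rho\big)
=2\iint a_{jk}\langle G_j,G_k\rangle,
\]
where $G_j=D_j\phi(x)\otimes\overline{\chi(y)}
+\phi(x)\otimes\overline{\tilde D_j\chi(y)}$. The last equality follows from
$D_j\phi\cdot\bar\phi=\frac12\p_j\rho+i\pi_j$.

Let $\Omega=\{(t,x,y):t\in I,\ |x-y-x_0|\le1/\nu\}$. The Hessian of $a$ is positive
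everywhere, and $(a_{jk}(x-y))\gtrsim\nu$ on $\Omega$. Hence
$\nu\int_\Omega|G|^2\les\la[\phi]^2[\chi]^2$. Next,
\[
|\p\phi(x)||\chi(y)|\le|G|+|A_x\phi(x)||\chi(y)|+|\phi(x)||\tilde D\chi(y)|,
\]
and $\|\tilde D\chi\|_Y\les\nu^{n/2}\|\chi\|_X$. It follows that, uniformly in
$x_0$,
\begin{equation}\label{local}
\nu^n\int_\Omega|\p\phi(x)|^2|\chi(y)|^2
\les(\nu^{n-1}\la+\nu^n)[\phi]^2[\chi]^2+\nu^n\|\phi\|_X^2\|\chi\|_X^2.
\end{equation}
By frequency localization,
$|\chi|^2+\nu^{-2}|\p\chi|^2\les\nu^n\langle\nu\,\cdot\rangle^{-n-1}*|\chi|^2$.
Since $\phi$ is annular, it is the convolution of $\la^{-1}\p\phi$ with a kernel of
bounded $L^1$ norm. Summing translates of \eqref{local} proves the lemma.
\end{proof}

\section{The gauge and the linear estimate}\label{gauge}

Let $u_0$ be $K$-admissible, $0<\beta\le\beta_0$ and $0<T\le1$. Our small parameter
is
\begin{equation}\label{eta}
\eta(T)=\big\|(h^{1/4}+\omega(h))\min\{1,T^{1/4}h^{-1/2}\}\big\|_*,
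\end{equation}
which satisfies $T^{1/4}\les\eta(T)$. If $\eta(T)$ is small enough,
Proposition~\ref{classical}(c) shows that $u^1$ exists on $[0,T]$, with
\begin{equation}\label{u1}
\|\p u^1\|_{L^\infty H^{4n+10}}+\|\p_tu^1\|_{L^\infty H^{4n+9}}\les1.
\end{equation}
Fix $h_0\in(0,1)$ and $T'\le T$ such that $u^h$ exists on $[0,T']$ for all
$h\in[h_0,1]$. Unless we say otherwise, $h$ ranges over $[h_0,1]$ and time norms
are taken over $[0,T']$.

\subsection{The gauge}

Choose a Hermitian bundle $N^\perp$ over $N$, with a unitary connection, such that
$TN\oplus N^\perp$ is trivial. In a unitary trivialization $N\times\CC^d$ the
direct sum connection has a connection form $\Gamma$. Extend $\Gamma$ to a
compactly supported $\mathfrak u(d)$-valued one-form on $\RR^p$, and let $\cF$ be
its curvature. We pull this connection back by $u^h$. Sections of $(u^h)^*TN$ are
then sections of the larger bundle, with the same covariant derivatives.

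\begin{lemma}\label{base}
Let $U_\sigma=e^{\sigma\Delta}u_0^1$. There is a unitary frame along $u^1$ whose
connection coefficients satisfy $A^1_t=0$ and
\begin{gather}
\|A^1_x\|_{L^\infty L^{2n}}+\|A_x^1\|_{L^\infty W^{n+3,\infty}}
+\|\p A_x^1\|_{L^\infty W^{1,n}}\les1,\label{A1}\\
|A^1_x(t,x)|\les\int_0^\infty|\Delta U_\sigma||\p U_\sigma|(x)\,d\sigma
+\int_0^T|\p_tu^1||\p u^1|(t',x)\,dt'.\label{A1pt}
\end{gather}
\end{lemma}

\begin{proof}
For $k\ge1$ we have $\|\p^kU_\sigma\|_\infty\les_k\langle\sigma\rangle^{-k/2}$ and
$\|\p^kU_\sigma\|_n\les_k\langle\sigma\rangle^{(1-k)/2}$. Pull $\Gamma$ back by
$(\sigma,x)\mapsto U_\sigma(x)$, and take a frame that is parallel in $\sigma$.
Then
\[
\p_\sigma A_j=F_{\sigma j}=\cF(U_\sigma)(\Delta U_\sigma,\p_jU_\sigma).
\]
The covariant derivatives of $F_{\sigma j}$ of order $k\ge0$ are
$O(\langle\sigma\rangle^{-(3+k)/2})$ in $L^\infty$ and
$O(\langle\sigma\rangle^{-(2+k)/2})$ in $L^n$. By induction on $k$, each
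$\p^kA_j(\sigma)$ converges uniformly as $\sigma\to\infty$. The limit connection is
flat, because $F_{jk}\to0$. After a change of frame independent of $\sigma$, it is
therefore zero, and $A_j(\sigma)=-\int_\sigma^\infty F_{\sigma'j}\,d\sigma'$.

A second induction now gives
$\|\p^kA_j(\sigma)\|_\infty\les_k\langle\sigma\rangle^{-1/2}$. Consequently
$\|\p^kF_{\sigma j}\|_n\les_k\langle\sigma\rangle^{-3/2}$ for $k\ge1$. Also
$\|F_{\sigma j}\|_{2n}\les\langle\sigma\rangle^{-5/4}$. This proves \eqref{A1} and
\eqref{A1pt} at $t=0$. Extend the frame at $\sigma=0$ by parallel transport in $t$.
Then $\p_tA_j^1=\cF(\p_tu^1,\p_ju^1)$, and \eqref{u1} gives the bounds for $t>0$.
\end{proof}

Extend this frame to $h<1$ by parallel transport in $h$. Its connection
coefficients $A^h$ satisfy
\begin{equation}\label{dhA}
h\p_hA^h_\mu=\cF(u^h)(\psi_h,\p_\mu u^h),\qquad\mu=t,1,\dots,n.
\end{equation}
Let $\Psi_h$ be the $\CC^d$-valued function that represents $\psi_h$ in this frame.
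Let $L^h$ be the operator $L$ formed with $A^h$. The $\cX$ norm of a section is
always computed in this frame.

\subsection{The bootstrap hypothesis}

Put $c(h)=C_0(h^{1/4}+\omega(h))$. By \eqref{data} we can choose $1\le C_0\les1$ so
that $\|g_h\|_2\le h^{n/2}c(h)$ and $\|D^k\psi_h(0)\|_2\le h^{n/2-k}c(h)$ for
$k\le2n+4$. Let $M\ge1$ be a constant to be chosen later. For the rest of this
section we assume that, for all $h\in[h_0,1]$ and $0\le k\le2n+4$,
\begin{equation}\label{boot}
\|D^k\psi_h\|_{L^\infty L^2}\le2h^{n/2-k}c(h),\qquad
\|D^k\psi_h\|_{\cX}\le Mh^{n/2-k}c(h).
\end{equation}

\emph{Implicit constants will not depend on $M$, $h_0$, $\beta$, $T$ or $T'$.} The
letter $\e$ stands for any quantity of the form $C_M\eta(T)^\theta$, where
$\theta>0$ and $C_M$ depends only on $M$, $n$, $N$, $\beta_0$, $K$. It may change
from line to line. We take $\eta(T)$ so small, depending on $M$, that every $\e$
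that occurs is small. Set
\[
e(h)=Mc(h)\min\{1,T^{1/4}h^{-1/2}\}.
\]
Then $\sup c+\|c\|_*\les1$ and $\sup e+\|e\|_*\le\e$. Also $c(1)\ge1$ and
$e(1)\ge T^{1/4}$. For $h\le h'$ we have $c(h')\le(h'/h)^{1/4}c(h)$, and the same
holds for $e$.

\begin{lemma}\label{bounds}
{\rm(a)} Let $k\le n+4$, and let $\xi$ be any of $D^k\psi_h$, $\p^k\psi_h$,
$\p^k\Psi_h$. Then
\[
\|\xi\|_{L^\infty L^2}\les h^{n/2-k}c(h),\qquad\|\xi\|_X\les h^{n/2-k}e(h),\qquad
\|\xi\|_Y\les h^{1-k}e(h).
\]

{\rm(b)} For $1\le k\le n+4$ we have $|D^ku^h|\les h^{-k}c(h)$ and
$|\p^{k-1}A^h_x|\les h^{-k}$.

{\rm(c)} We have $\|\p u^h\|_{L^\infty L^n}\les1$ and $\|\p u^h\|_Y\le\e$. For
$k=2,3$ we have $\|\p^ku^h\|_Y\les h^{1-k}e(h)$.

{\rm(d)} For $h\le h'$ we have $\|A^h_x-A^{h'}_x\|_{L^2L^n}\le\e h'$. Moreover
\begin{gather*}
\|A^h_x\|_Y+\|A^h_t\|_{L^2L^n}
+\Big(\sum_\la\|P_\la\p A^h_x\|_{L^2L^n}^2\Big)^{1/2}\le\e,\\
\|F^h_{xx}\|_{L^2L^n}+h\|F^h_{tx}\|_{L^2L^n}\le\e.
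\end{gather*}
\end{lemma}

\begin{proof}
For $\xi=D^k\psi_h$, part (a) follows from \eqref{sob} applied to each half of
\eqref{boot}, together with H\"older's inequality in time. The first half of
\eqref{boot} also gives $|D^k\psi_h|\les h^{-k}c(h)$ for $k\le n+4$.

Commuting derivatives, we have
\[
|hD_hD^ku^h|\les|D^k\psi_h|+\sum|D^a\psi_h|\,|D^{b_1}u^h|\cdots|D^{b_m}u^h|,
\]
with $m\ge2$ and $a+\sum b_i=k$. Integrating from $h$ to $1$, we obtain the first
bound in (b) by induction on $k$. On the right side of \eqref{dhA}, an ordinary
derivative equals the covariant derivative minus a commutator with $A^h_x$. So
\eqref{A1}, \eqref{dhA} and another induction give the second bound in (b). The
rest of (a) now follows from \eqref{equiv} and its analogue in the frame.

For (c), write $u^1-u^h=\int_h^1\psi_{h'}\,dh'/h'$ and recall \eqref{u1}.
Lemma~\ref{sum} with $W=L^\infty L^2$ and $\alpha=n/2$ bounds $\p u^h$ in
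$L^\infty H^{n/2-1}\subset L^\infty L^n$. The same lemma with $W=Y$ and $\alpha=1$,
together with \eqref{LP}, gives $\|\p u^h\|_Y\les T^{1/4}+\|e\|_*$. The bounds for
$k=2,3$ follow by direct integration of (a).

The curvature bounds in (d) follow from (c), since $|F_{xx}|\les|\p u|^2$ and
$|F_{tx}|\les|\p^2u||\p u|$. By \eqref{dhA} and (a)--(c),
\[
\|h\p_hA^h_x\|_Y\les e(h)c(h),\qquad\|h\p_hA^h_t\|_{L^2L^n}\les e(h)^2,
\]
and for $k\le2$,
\[
\|\p^k(h\p_hA_x^h)\|_{L^2L^n}\les\sum_{a+b\le k}h^{a+b-k}
\|D^a\psi_h\|_Y\|D^{1+b}u^h\|_Y\les h^{1-k}e(h).
\]
Integrate these bounds in $h$, using \eqref{A1} at $h=1$. For the square sum, use
Lemma~\ref{sum} with $W=L^2L^n$ and $\alpha=1$.
\end{proof}

\subsection{The Strichartz estimate}

Let $I=[t_0,t_1]\subset[0,T']$. In the statements below, time norms are taken over
$I$ and $\xi\in C^1(I,H^\infty(\RR^n,\CC^d))$. The first step is to replace $A^h$,
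at frequency $\la$, by the connection of the solution at scale $1/\la$.

\begin{lemma}\label{para}
Let $h_\la=\max\{h,1/\la\}$, $\xi_\la=P_\la\xi$ and $f_\la=L^{h_\la}\xi_\la$. Then
\begin{equation}\label{flambda}
\Big(\sum_\la\|f_\la\|_{X'}^2\Big)^{1/2}\les\|L^h\xi\|_{X'}+\e\|\xi\|_{\cX}.
\end{equation}
With the connection $A^{h_\la}$, the function $\xi_\la$ is a wave of frequency
$\la$, and
\begin{equation}\label{size}
[\xi_\la]^2\les\|\xi_\la(t_0)\|_2^2+\|\xi_\la\|_X\|f_\la\|_{X'}+\e\|\xi_\la\|_X^2.
\end{equation}
\end{lemma}

\begin{proof}
Expanding the covariant derivatives, we have
\begin{equation}\label{expand}
L^h=\p_t-z\Delta-2zA^h_j\p_j-V^h,\qquad V^h=z(\p_jA^h_j+A_j^hA_j^h)-A_t^h,
\end{equation}
and $\|V^h\|_{L^2L^n}\le\e$ by Lemma~\ref{bounds}(d). Therefore
\[
f_\la=P_\la L^h\xi+P_\la(V^h\xi)-V^{h_\la}\xi_\la
+2z(A_j^h-A_j^{h_\la})\p_j\xi_\la+2z[P_\la,A_j^h]\p_j\xi.
\]
The first two terms are handled by \eqref{LP}. The next two have $X'$ norm at most
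$\e\|\xi_\la\|_X$.

In the commutator we write $\xi=\sum\xi_\nu$. The kernel representation of $P_\la$
gives
\[
\|[P_\la,A_j^h]\p_j\xi_\nu\|_{X'}\les\la^{-1}\|\p A^h_x\|_{L^2L^n}\|\p\xi_\nu\|_X
\le\e\,(\nu/\la)\|\xi_\nu\|_X.
\]
Schur's test thus disposes of the terms with $\nu\le4\la$. For $\nu\ge8\la$ the
commutator equals $P_\la(\tilde P_\nu A^h_j\,\p_j\xi_\nu)$, where $\tilde P_\nu$ is
a smooth projection onto $|\zeta|\approx\nu$ that does not depend on $\la$. By
\eqref{LP} and Minkowski's inequality, the $\ell^2_\la X'$ norm of the sum of these
terms is at most a constant times
\[
\sum_\nu\|\tilde P_\nu\p A^h_x\|_{L^2L^n}\|\xi_\nu\|_X\le\e\|\xi\|_{\cX}.
\]
This proves \eqref{flambda}.

Now let $D$ denote the connection $A=A^{h_\la}$. By Lemma~\ref{bounds} we have
$|A_x|\les\la$, $|\p A_x|\les\la^2$ and
$\|A_x\xi_\la\|_{L^2L^2}\le\e\|\xi_\la\|_X$. The curvature terms in $[\xi_\la]^2$
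are at most $\e\|\xi_\la\|_X^2$. Since
$D_t\xi_\la-iD_jD_j\xi_\la=f_\la+\beta D_jD_j\xi_\la$, we get
\[
[\xi_\la]^2\les\|\xi_\la\|_{L^\infty L^2}^2+\beta\la^2\|\xi_\la\|_{L^2L^2}^2
+\|\xi_\la\|_X\|f_\la\|_{X'}+\e\|\xi_\la\|_X^2.
\]
For $\la=1$ the second term is dominated by the first. For $\la\ge2$ we have
$\la\|\xi_\la\|_2\les\|D\xi_\la\|_2+\|A_x\xi_\la\|_2$. In both cases \eqref{size}
follows from \eqref{energy}.
\end{proof}

The next lemma is the point at which the choice of gauge matters. In the
connection, the undifferentiated factor always has the higher frequency.

\begin{lemma}\label{magnetic}
Let $\phi$ and $w$ be annular waves of frequency $\la\ge2$ on $I$, and let
$h\ge1/\la$. Write $\Lambda(\phi)=[\phi]+\e\|\phi\|_X$. Then
\[
\int_I\!\int|A^h_x||\p\phi||w|\,dx\,dt\les\Lambda(\phi)\Lambda(w).
\]
\end{lemma}

\begin{proof}
Put $|\phi|_\la=|\phi|+\la^{-1}|\p\phi|$ and $W_h=|\Psi_h|+h|\p\Psi_h|$. We first
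prove two bilinear bounds. They hold equally with $w$ in place of $\phi$.

The linearized equation, \eqref{boot} and Lemma~\ref{bounds}(c) give
$\|L^h\Psi_h\|_{X'}\le\e h^{n/2}c(h)$. By Lemma~\ref{bounds}(a),
\begin{align*}
\|P_\nu\Psi_h\|_{L^\infty L^2}&\les h^{n/2}c(h)\langle\nu h\rangle^{-n-4},\\
\|P_\nu\Psi_h\|_X&\les h^{n/2}e(h)\langle\nu h\rangle^{-n-4}.
\end{align*}
Apply Lemma~\ref{para} to $\Psi_h$. Since $e\le Mc$ and we may assume
$\e M^2\le1$, it shows that $P_\nu\Psi_h$ is a wave of size
$\les h^{n/2}c(h)\langle\nu h\rangle^{-n/2-2}$. Summing Lemma~\ref{bilinear} over
$\nu$, we obtain for every $h\ge1/\la$
\begin{equation}\label{bil1}
\big\|W_h|\phi|_\la\big\|_{L^2L^2}
\les(h/\la)^{1/2}c(h)[\phi]+\la^{-1}e(h)\|\phi\|_X
\les(h/\la)^{1/2}\gamma(h)\Lambda(\phi).
\end{equation}
Here $\gamma=c+e/\|e\|_*$, so that $\|\gamma\|_*\les1$.

Next let $f\in H^\infty$ be independent of time. Let $\dot P_\nu$,
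$\nu\in2^{\mathbb Z}$, be the homogeneous dyadic projections. With the flat
connection, $\dot P_\nu f$ is a wave of size $\les(1+\nu)\|\dot P_\nu f\|_2$, and
$\|\dot P_\nu f\|_X\les T^{1/4}\nu^{1/2}\|\dot P_\nu f\|_2$. Lemma~\ref{bilinear}
gives
\begin{equation}\label{bil2}
\big\||f||\phi|_\la\big\|_{L^2L^2}\les\la^{-1/2}\|f\|_\dagger\Lambda(\phi),
\quad
\|f\|_\dagger=\sum_\nu\nu^{\frac{n-1}2}(1+\nu)\|\dot P_\nu f\|_2.
\end{equation}
Note that $\|f\|_\dagger\les\|f\|_{H^{n+1}}$. Writing
$\p u^1(t)=\p u^1(0)+\int_0^t\p\p_tu^1$ and using \eqref{u1}, we deduce that
$\||\p u^1||\phi|_\la\|_{L^2L^2}\les\la^{-1/2}\Lambda(\phi)$.

We have $D_h\p_ju^h=h^{-1}D_j\psi_h$ and $|D\psi_h|\les h^{-1}W_h$. Hence
\eqref{dhA} yields
\[
|A_x^h|\les|A^1_x|+\int_h^1W_{h'}\Big(|\p u^1|
+\int_{h'}^1\frac{W_{h''}}{h''}\frac{dh''}{h''}\Big)\frac{dh'}{h'}.
\]
In each product we pair one factor with $w$ and the other with $\p\phi$, and apply
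the Cauchy--Schwarz inequality. The powers of $\la$ cancel. By \eqref{bil1} and
Schur's test, the integral above contributes at most $\Lambda(\phi)\Lambda(w)$
times a constant multiple of
\[
\int_0^1(h')^{1/2}\gamma(h')\frac{dh'}{h'}
+\iint_{h'<h''\le1}\Big(\frac{h'}{h''}\Big)^{1/2}\gamma(h')\gamma(h'')
\frac{dh'}{h'}\frac{dh''}{h''}\les1.
\]
For $A_x^1$ we use \eqref{A1pt} and \eqref{bil2}. The second integral in
\eqref{A1pt} is controlled by \eqref{u1}. For the first, let
$a_\nu=(1+\nu)\nu^{n/2-1}\|\dot P_\nu\p u_0^1\|_2$. Then
\[
\int_0^\infty\|\Delta U_\sigma\|_\dagger\|\p U_\sigma\|_\dagger\,d\sigma
\les\sum_{\nu,\mu}\frac{\nu^{3/2}\mu^{1/2}}{\nu^2+\mu^2}\,a_\nu a_\mu
\les\sum_\nu a_\nu^2\les1.\qedhere
\]
\end{proof}

\begin{proposition}\label{strichartz}
Under the hypothesis \eqref{boot},
\[
\|\xi\|_{L^\infty L^2}+\|\xi\|_{\cX}\les\|\xi(t_0)\|_2+\|L^h\xi\|_{X'}.
\]
\end{proposition}

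\begin{proof}
We claim that, in the notation of Lemma~\ref{para},
\begin{equation}\label{claim}
\|\xi_\la\|_X\les[\xi_\la]+\|f_\la\|_{X'}+\e\|\xi_\la\|_X.
\end{equation}
For $\la=1$ this is Bernstein's inequality. Let $\la\ge2$, and let $G$ be a test
function with $\|G\|_{X'}\le1$. Let $\tilde P_\la$ be a smooth self-adjoint
projection onto $\la/4\le|\zeta|\le4\la$ with $\tilde P_\la P_\la=P_\la$. Solve
\[
-\p_tw-\bar z\Delta w=\tilde P_\la G,\qquad w(t_1)=0.
\]
The heat semigroup is a contraction on $L^q$, so
$\|e^{t\bar z\Delta}\|_{L^{q'}\to L^q}\les t^{-1/2}$ uniformly in $\beta$. The
Hardy--Littlewood--Sobolev inequality gives $\|w\|_X\les1$. The energy identity
then gives $\|w\|_{L^\infty L^2}^2+\beta\la^2\|w\|_{L^2L^2}^2\les1$. Thus $w$, with
the flat connection, is an annular wave with $\Lambda(w)\les1$. By \eqref{expand},
\[
\iint\langle\xi_\la,G\rangle=\int\langle\xi_\la,w\rangle\Big|_{t=t_0}
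+\iint\big\langle f_\la+V^{h_\la}\xi_\la+2zA_j^{h_\la}\p_j\xi_\la,\,w\big\rangle.
\]
Lemma~\ref{magnetic} bounds the term containing $A_j^{h_\la}$, and \eqref{claim}
follows.

Combining \eqref{claim} with \eqref{size} and absorbing terms, we get
$\|\xi_\la\|_X\les\|\xi_\la(t_0)\|_2+\|f_\la\|_{X'}$. Square, sum in $\la$, and use
\eqref{flambda}. After absorbing $\e\|\xi\|_{\cX}$, this is the $\cX$ bound. The
$L^\infty L^2$ bound then follows from \eqref{energy}.
\end{proof}

\section{$h$-independent estimates}

\begin{theorem}\label{uniform}
Let $n\ge2$. For every $K$ there is $\eta_*>0$, depending only on $K$, $n$, $N$ and
$\beta_0$, with the following property. Suppose that $u_0$ is $K$-admissible,
$T\le1$ and $\eta(T)\le\eta_*$. Then for all $0<\beta\le\beta_0$ and $0<h\le1$ the
solution $u^h$ exists on $[0,T]$, we have $\|\p u^h\|_Y\le1$, and for all $k\ge0$
\begin{equation}\label{final}
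\|\p u^h\|_{L^\infty H^k}\les_kh^{-k},\qquad
\|\p^k\psi_h\|_{L^\infty L^2}\les_kh^{-k}\|g_h\|_2.
\end{equation}
If $n=1$ and $u_0$ is $K$-admissible, then $u^h$ exists for all time. In this case
\eqref{final} holds on every interval $[0,T]$, with constants that also depend on
$T$.
\end{theorem}

\begin{proof}
The case $n=1$ is treated in Appendix~\ref{oneD}. Let $n\ge2$. Fix $h_0$, and
assume \eqref{boot} on $[0,T']$.

\emph{Step 1: derivatives of $u^h$.} By \eqref{Lu}, Lemma~\ref{product} and
Lemma~\ref{bounds}(c), on any subinterval we have
\[
\|LD^\ell u^h\|_{X'}\les_\ell\|\p u^h\|_Y^2\|D^\ell u^h\|_X.
\]
Since $\|\p u^h\|_Y\le1$, we can split $[0,T']$ into $O_\ell(1)$ intervals on each
of which Proposition~\ref{strichartz} absorbs this term. With \eqref{data} we
obtain
\begin{equation}\label{high}
\|D^\ell u^h\|_{L^\infty L^2}+\|D^\ell u^h\|_X\les_\ell h^{n/2-\ell},
\qquad\ell\ge n/2.
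\end{equation}
For $\ell\ge n/2$, \eqref{sob} now gives $|D^\ell u^h|\les_\ell h^{-\ell}$ and
$\|D^\ell u^h\|_Y\les_\ell h^{1-\ell}$. For lower orders, the pointwise bound is
contained in Lemma~\ref{bounds}(b). Interpolating in $Y$ between the orders $1$ and
$2b+n$ by \eqref{interp}, we conclude that for all $b\ge1$
\begin{equation}\label{allb}
|D^bu^h|\les_bh^{-b},\qquad\|D^bu^h\|_Y\les_b\|\p u^h\|_Y^{1/2}h^{1-b}.
\end{equation}
The first bound in \eqref{final} holds on $[0,T']$, by \eqref{high}, the energy
inequality, \eqref{interp} and \eqref{equiv}.

\emph{Step 2: derivatives of $\psi_h$.} In \eqref{Lxi}, place $D^a\psi_h$ in $X$,
two of the other factors in $Y$, and the rest in $L^\infty$. By \eqref{allb}, on
any subinterval $I$,
\begin{equation}\label{source}
\|LD^k\psi_h\|_{X'}\les_k\|\p u^h\|_{Y(I)}\sum_{a\le k}h^{a-k}\|D^a\psi_h\|_X.
\end{equation}
Subdivide time again, and apply Proposition~\ref{strichartz} and \eqref{data}. We
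obtain
\begin{equation}\label{psi}
\|D^k\psi_h\|_{L^\infty L^2}+\|D^k\psi_h\|_{\cX}\le C_kh^{-k}\|g_h\|_2,
\end{equation}
where $C_k$ does not depend on $M$. By \eqref{equiv}, this gives the second bound
in \eqref{final} on $[0,T']$.

\emph{Step 3: closing the bootstrap.} Choose $M=2+2\max_{k\le2n+4}C_k$. Then
\eqref{psi} gives the second half of \eqref{boot} with $M/2$ in place of $M$. For
$k\le2n+4$, \eqref{energy}, \eqref{source} and \eqref{psi} give
\[
\|D^k\psi_h\|_{L^\infty L^2}^2\le\|D^k\psi_h(0)\|_2^2
+2\|D^k\psi_h\|_X\|LD^k\psi_h\|_{X'}\le(1+\e)h^{n-2k}c(h)^2.
\]
With $M$ fixed, choose $\eta_*$ so small that this improves the constant $2$ in
\eqref{boot} to $3/2$, and that the finitely many smallness conditions of
Section~\ref{gauge} hold.

By Proposition~\ref{classical}(b), the norms in \eqref{boot} are continuous in
$T'$, uniformly for $h\in[h_0,1]$, and \eqref{boot} holds for small $T'$. By
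Proposition~\ref{classical}(a),(b) and the first bound in \eqref{final}, the family
can be continued as long as \eqref{boot} holds. Hence it exists on $[0,T]$ and
satisfies \eqref{boot} there. As $h_0$ was arbitrary, the proof is complete.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Call a bounded set $\mathcal B\subset\cH^{s_n}$ \emph{tight} if
\[
\lim_{R\to\infty}\ \sup_{u_0\in\mathcal B}
\int_{|\zeta|>R}|\zeta|^{n-2}|\widehat{\p u_0}|^2d\zeta=0.
\]
Single points are tight. So are bounded subsets of $\cH^s$ when $s>n/2$ and
$s\ge1$. We construct $\cU$ containing a given tight set $\mathcal B$.

On $\mathcal B$ we have $\omega(h)\to0$ as $h\to0$ and $\eta(T)\to0$ as $T\to0$,
uniformly. Both $\omega(h)$ and $\eta(T)$ are Lipschitz functions of
$\p u_0\in H^{n/2-1}$, uniformly in $h$ and $T$. By \eqref{dist}, there are $h_1>0$
and a bounded open neighborhood $\cU$ of $\mathcal B$ on which
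$\dist(v_h,N)\le\delta_0$ for $h\le h_1$. Rescaling is a homeomorphism of every
$\cH^s$ and preserves tightness, so we may assume $h_1=1$. Then all elements of
$\cU$ are $K$-admissible for a single $K$. If $n\ge2$, we next choose $T$ and
shrink $\cU$ so that $\eta(T)\le\eta_*$ on $\cU$. If $n=1$, we let $T$ be
arbitrary.

Let $s\ge s_n$, $u_0\in\cU\cap\cH^s$ and $0<h'<h\le1$. For $\beta>0$,
\eqref{final} and Lemma~\ref{sum} give
\begin{equation}\label{cauchy}
\|u^h-u^{h'}\|_{L^\infty H^s}^2\les_s\int_{h'}^h\sigma^{-2s}\|g_\sigma\|_2^2
\frac{d\sigma}\sigma\les_s\int_{|\zeta|\ge1/h}|\zeta|^{2s-2}
|\widehat{\p u_0}|^2d\zeta.
\end{equation}
By Lemma~\ref{stable}, $u^h$ also exists on $[0,T]$ when $\beta=0$. The estimate
\eqref{cauchy}, the first bound in \eqref{final} and, for $n\ge2$, the bound
$\|\p u^h\|_Y\le1$ all pass to this limit.

At $t=0$, \eqref{cauchy} and the convergence $u_0^h-u_0\to0$ in $L^2$ show that
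$u_0^h-u_0\to0$ in $H^s$. In particular $\cU\cap\cH^\infty$ is dense in
$\cU\cap\cH^s$. Moreover $u^h-u_0^h$ converges in $C([0,T],H^s)$ to a limit, which
we write as $u-u_0$. The convergence is uniform on compact subsets of
$(\cU\cap\cH^s)\times[0,\beta_0]$. The map $u$ takes values in $N$, and it solves
\eqref{weak} because $\p u^h\to\p u$ in $C([0,T],L^2)$. For $n\ge2$, Fatou's lemma
gives $\p u\in Y$. If $u_0\in\cH^\infty$, the convergence holds for every $s$, so
$u$ is a smooth solution. It is unique by Lemma~\ref{stable}. This proves (i).

For fixed $h$, the map $u_0\mapsto u_0^h$ is continuous from $\cU$ to $\cH^1$. By
\eqref{final} and Lemma~\ref{stable}, $(u_0,\beta)\mapsto u^h-u_0^h$ is therefore
continuous with values in $C([0,T],H^s)$. Hence so is the limit $u-u_0$. The
extension is unique by density, which proves (ii). Part (iii) follows from the
choice of $\mathcal B$. When $n=1$ we exhaust $\cH^1$ by bounded sets, noting that
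the extensions agree where they overlap.\qed

\appendix

\section{Proof of Theorem \ref{uniform} for $n=1$}\label{oneD}

Write $u=u^h$ and $\tau=D_xu_x$. The energy identity gives
$\|u_x\|_{L^\infty L^2}^2+\beta\|\tau\|_{L^2L^2}^2\les1$ throughout the lifespan.
As in \cite{CSU,RRS}, we use a unitary frame of $u^*TN$ that is parallel in $x$. We
also take it parallel in $t$ along $x=0$. Then $A_x=0$, $A_t(t,0)=0$ and
$\p_xA_t=R(u_x,J\tau)+\beta R(u_x,\tau)$. The K\"ahler identity
$R(J\cdot,J\cdot)=R(\cdot,\cdot)$ gives
\[
2R(u_x,J\tau)=D_x\big(R(u_x,Ju_x)\big)-(\nabla_{u_x}R)(u_x,Ju_x).
\]
Hence $\|A_t\|_\infty\les\|u_x\|_\infty^2+\|u_x\|_3^3+\beta\|u_x\|_2\|\tau\|_2$.

Let $I=[t_0,t_1]$ with $|I|\le1$, and let $S=L^\infty L^2\cap L^4L^\infty$ on $I$.
Then
\[
\|A_t\|_{L^1L^\infty}+\|Lu_x\|_{L^1L^2}\les|I|^{1/2}(1+\|u_x\|_S^2).
\]
The Strichartz estimate for $e^{it\p_x^2}$ holds also for $e^{tz\p_x^2}$, uniformly
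in $\beta$, because the heat semigroup is a contraction on $L^2$ and $L^\infty$.
Thus
\[
\|\xi\|_S\les\|\xi(t_0)\|_2+\|L\xi\|_{L^1L^2}+\|A_t\|_{L^1L^\infty}\|\xi\|_S.
\]
Take $\xi=u_x$ and use a continuity argument. We find $T_1>0$, depending only on
$K$, $N$ and $\beta_0$, such that for $|I|\le T_1$
\begin{equation}\label{str1}
\|u_x\|_S\les1,\qquad\|\xi\|_S\les\|\xi(t_0)\|_2+\|L\xi\|_{L^1L^2}.
\end{equation}

From now on constants may depend on $T$, and norms are taken over the part of
$[0,T]$ on which $u$ exists. We show by induction that
$\|D^\ell u\|_S\les_\ell h^{1-\ell}$. The case $\ell=1$ is \eqref{str1}. Once the
bound is known for $b$ and $b+1$, Sobolev's inequality gives $|D^bu|\les_bh^{-b}$.
Let $\ell\ge2$, and estimate the terms of \eqref{Lu} in $L^1L^2$.
\begin{itemize}
\item The term $|u_x|^2|D^\ell u|$ is absorbed by \eqref{str1} on short intervals.
\item In any other term with $m\le4$, we place all factors in $S$. This gives
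$O(h^{m-\ell-2})$, which is $O(h^{1-\ell})$.
\item If $m\ge5$, then every $b_i\le\ell-2$. We place three factors in $S$ and the
rest in $L^\infty$, and again obtain $O(h^{1-\ell})$.
\end{itemize}
Together with \eqref{data}, this completes the induction. The first bound in
\eqref{final} follows, and $u$ is global by Proposition~\ref{classical}(a).

Finally, \eqref{Lxi} and \eqref{energy} show that
$y=\sum_{a\le k}h^a\|D^a\psi_h\|_2$ satisfies
\[
y'\les_ky\sum_{b=1}^{k+1}h^{2b-2}\|D^bu\|_\infty^2.
\]
The sum on the right is bounded in $L^1(0,T)$. Gronwall's inequality, \eqref{data}
and \eqref{equiv} give the second bound in \eqref{final}.\qed

\section{Proof of Proposition \ref{sharp}}

Embed the torus in $\CC^2$ by
$\iota(\theta)=(e^{i\operatorname{Re}\theta},e^{i\operatorname{Im}\theta})$, and
let $Q=\iota(0)$. Then $\iota(\theta)$ solves \eqref{flow} with $\beta=0$ whenever
$\p_t\theta=i\Delta\theta$. Fix a nonzero real function $\chi\in C_c^\infty(\RR^n)$.
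For large $\kappa$ put $\theta=\kappa e^{it\Delta}\chi$ and $U=\iota(\theta)-Q$. By
the dispersive estimate, $|\theta(\pm t_\kappa)|\le1$ for
$t_\kappa=C\kappa^{2/n}$. Also $\|U(0)\|_2\les1$ and $\|\p U(0)\|_2\approx\kappa$.

If $s<1$, interpolation gives $\|U(0)\|_{H^s}\les\kappa^s$. Since $\iota$ is
bi-Lipschitz on the unit disc, the description of $\dot H^s$ by differences gives
\[
\|U(t_\kappa)\|_{\dot H^s}\approx\|\theta(t_\kappa)\|_{\dot H^s}\approx\kappa.
\]
If $s>1$, Moser's inequality gives $\|U(-t_\kappa)\|_{H^s}\les\kappa$, while
interpolation gives $\|U(0)\|_{\dot H^s}\gtrsim\kappa^s$.

In both cases, after a translation in time, we have a solution whose norm grows
from $O(\kappa^{\min\{1,s\}})$ to at least a multiple of $\kappa^{\max\{1,s\}}$ in
time $t_\kappa$. Replace $U$ by $U(t/\delta^2,x/\delta)$, where
$\delta^{n/2-s}=\kappa^{-(1+s)/2}$. The initial $H^s$ norm becomes
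$O(\kappa^{-|s-1|/2})$, and the final $\dot H^s$ norm is at least a multiple of
$\kappa^{|s-1|/2}$. The elapsed time is
$\delta^2t_\kappa=C\kappa^{2/n-2(1+s)/(n-2s)}$, which tends to $0$ as
$\kappa\to\infty$.\qed

\end{document}
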